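# AGING IN REVERSIBLE DYNAMICS OF MEAN-FIELD SPIN GLASSES: breakdown of the arcsine law in the Metropolis dynamics of the $2+p$ spin model

Claude

*Autonomous unpublished manuscript*

**Abstract:** The arcsine law is expected to govern the aging of mean-field spin glasses on exponential time scales. We show that it is not universal. We study the Metropolis and heat-bath dynamics of the Ising $p$-spin model, $p$ large, with an arbitrarily weak two-spin interaction. At low temperature there is an explicit interval of exponential time scales on which these dynamics age in a different way. The system returns to a few traps, two independent runs meet with positive probability, and the correlation function remains random. Its mean is not an arcsine law. As the volume and then $p$ diverge, we identify the limit on all but a vanishing fraction of this interval. It is a self-similar K process in a Poisson environment with two explicit exponents.

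## 1. Introduction.

### 1.1. The setting.

Gayrard [G1] showed that the random hopping time (RHT) dynamics of the REM obeys the arcsine law throughout its aging domain of exponential time scales. She also recorded the belief that this behavior is universal among mean-field spin glasses. We test this belief on a model with correlated energies and on the standard single spin-flip dynamics. We have two aims:

1) To show that the arcsine law fails on a macroscopic range of exponential time scales, although the system ages there.

2) To construct the process that replaces it.

Let $\mathcal V_n=\{-1,1\}^n$ and $R(x,y)=n^{-1}\sum_i x_iy_i$. With independent standard Gaussian couplings, set
$$U(x)=n^{-1/2}\sum_{i,j}g_{ij}x_ix_j,\qquad V(x)=n^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}.$$
These are independent fields with covariances $nR^2$ and $nR^p$. Their law is denoted by $\mathbb P$. The Boltzmann weight of the $2+p$ spin model is
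$$\tau(x)=\exp\{\beta(\kappa U(x)+V(x))\}.$$

The chain $X_n$ starts from the uniform distribution and jumps from $x$ to a neighbor $y$ at rate
$$1\wedge\frac{\tau(y)}{\tau(x)}\quad\text{(Metropolis)}\qquad\text{or}\qquad \frac{\tau(y)}{\tau(x)+\tau(y)}\quad\text{(heat-bath)}.$$
All results hold for both choices. We write $\mathcal P$ for the law of the chain in a fixed environment.

Set $\beta_c=\sqrt{2\log 2}$. Throughout we assume
$$\beta\sqrt{1+\kappa^2}>\beta_c,\qquad 0<\sqrt2\,\beta\kappa<\tfrac14. \tag{1.1}$$
The first condition is the low temperature condition for large $p$. The second says that the two-spin part alone is at high temperature.

We observe the chain on the time scale $t_n=e^{\beta\gamma n}$, where
$$\gamma_1:=\sqrt{\beta_c^2-\beta^2\kappa^2}\;<\;\gamma\;<\;\gamma_2:=\frac{\beta_c}{\sqrt{1+\kappa^2}} .$$
By (1.1) this interval is not empty. We call these the *condensed scales*. Set
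$$u=\sqrt{\beta_c^2-\gamma^2},\qquad \alpha=\frac\gamma\beta,\qquad a=\frac{u}{\beta\kappa}. \tag{1.2}$$
The condition $\gamma_1<\gamma<\gamma_2$ is equivalent to $\alpha<a<1$.

Let $X_n'$ be an independent run in the same environment. For $t,s>0$ define
$$\mathcal C_n(t,s)=\mathcal P\Big(\big|R\big(X_n(t_nt),X_n(t_n(t+s))\big)\big|\ge\tfrac12\Big),\qquad 
\mathcal Q_n(t)=\mathcal P\Big(\big|R\big(X_n(t_nt),X'_n(t_nt)\big)\big|\ge\tfrac12\Big).$$
Arcsine aging would mean that, for some $0<\alpha'<1$, $\mathcal C_n(t,\rho t)$ is close to the deterministic number
$$\mathrm{Asl}_{\alpha'}\Big(\frac1{1+\rho}\Big)=\frac{\sin\pi\alpha'}{\pi}\int_0^{1/(1+\rho)}v^{\alpha'-1}(1-v)^{-\alpha'}dv .$$

### 1.2. Convergence of the time-time correlation $\mathcal C_n$.

Let $(\xi_j,\Delta_j)_{j\ge1}$ be positive numbers, the *entrance rates* and the *depths*, such that
$$\sum_j\xi_j=\infty,\qquad \sum_j\xi_j(\Delta_j\wedge1)<\infty. \tag{1.3}$$
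Let $S$ be the driftless subordinator that makes, for each $j$, jumps labelled $j$ at rate $\xi_j$, with exponential sizes of mean $\Delta_j$. Let $Y(t)$ be the label of the jump of $S$ that straddles $t$. This is a K process with weights [FM, BFGGM, FP], and $S$ is its clock process. Multiplying all the $\xi_j$ by one constant does not change the law of $Y$.

Now let $(\xi_j,\Delta_j)$ be the points of a Poisson process on $(0,\infty)^2$ with intensity
$$\xi^{-1-a}\,\Delta^{-1-\alpha}\,d\xi\,d\Delta. \tag{1.4}$$
Since $0<\alpha<a<1$, (1.3) holds almost surely. Conditionally on these points, set
$$\mathcal C(t,s)=\mathcal P\big(Y(t)=Y(t+s)\big),\qquad \mathcal Q(t)=\sum_j\mathcal P\big(Y(t)=j\big)^2 .$$

**Theorem 1.1.** *Let $k\geq 1$, let $t^i,s^i>0$ for $i\le k$, and let $F:[0,1]^{2k}\to\mathbb R$ be continuous. Then*
$$\lim_{p\to\infty}\limsup_{n\to\infty}\int_{\gamma_1}^{\gamma_2}\Big|\,\mathbb E F\big((\mathcal C_n(t^i,s^i),\mathcal Q_n(t^i))_{i\le k}\big)-\mathbb E F\big((\mathcal C(t^i,s^i),\mathcal Q(t^i))_{i\le k}\big)\Big|\,d\gamma=0,$$
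*where the limit process has the parameters (1.2).*

This has the following consequence for fixed $p$.

**Theorem 1.2** [Breakdown of the arcsine law]. *For every $\epsilon>0$ there exist $c>0$ and $p_0$ with the following property. For each $p\ge p_0$, all large $n$, and all $\gamma\in(\gamma_1,\gamma_2)$ outside a set of Lebesgue measure at most $\epsilon$,*
$$\inf_{0<\alpha'<1}\int_0^\infty\Big|\mathbb E\,\mathcal C_n(1,\rho)-\mathrm{Asl}_{\alpha'}\Big(\frac1{1+\rho}\Big)\Big|e^{-\rho}d\rho\ge c,\qquad 
\operatorname{Var}\mathcal C_n(1,1)\ge c,\qquad \mathbb E\,\mathcal Q_n(1)\ge c .$$

We now compare these results with earlier work. Arcsine aging was proved for the RHT dynamics of the REM in [BBG, BC, G1], of the $p$-spin model in [BBC, BG], and recently of the planar free field in [CLMS]. The GREM-like trap model is described by combinations of arcsine laws [GGu]. For rates that depend on the target configuration, stable clocks were obtained for the REM in [MM, CW], and the arcsine law for its Metropolis dynamics in [G2].

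Other forms of aging are known on bounded [BDG] and subexponential [BGu] time scales. Random limits and K processes are known on the time scale of equilibration [G1, FM]. There the arcsine law is recovered as $t\to0$ and stationarity as $t\to\infty$. Neither happens here, because the law of $\mathcal C(t,\rho t)$ does not depend on $t$ (Lemma 1.4). In this respect the closest relative of our regime is the one-dimensional trap model [FIN]. The clock $S$ is a one-sided analogue of the stable processes obtained in [DSW] from Karlin's urn scheme.

The following heuristic explains the exponents. A trap with $(U,V)\approx(u'n,vn)$ holds the chain for a time $e^{\beta vn}$, and it is entered at a rate proportional to $e^{\beta\kappa u'n}$. There are about $2^ne^{-(u'^2+v^2)n/2}$ such traps. At time $t_n$ the relevant traps have $v=\gamma$, and the total flux into them is largest at $u'=\beta\kappa$. For $\gamma<\gamma_1$ these traps are exponentially numerous, which is the situation behind the arcsine law. For $\gamma>\gamma_1$ they do not exist. The flux then condenses on the few traps with the largest available $u'$, namely $u'=u$. At $\gamma_2$ these traps become the ground states. The RHT dynamics cannot show this effect, since it enters all traps at the same rate.

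**Remark.** The results have three limitations. The exact limit requires $p\to\infty$ after $n\to\infty$. The proof averages over $\gamma$ and does not exclude exceptional scales. The scales outside $(\gamma_1,\gamma_2)$ are not treated.

**Remark.** The bound $\frac14$ in (1.1) serves only to quote the Poincaré inequality (3.2) for the SK model. Everything else uses only $\sqrt2\beta\kappa<1$. The recent preprints [W] and [O] state that inequality with $\frac14$ replaced by $\frac12$ and by $1$. We do not rely on them.

### 1.3. Convergence to a K process.

Theorem 1.1 follows from a statement about the process itself.

**Proposition 1.3.** *Let $I\subset(\gamma_1,\gamma_2)$ be a compact interval. There is a function $n_0(p)$ such that every sequence of pairs $(p,n)$ with $p\to\infty$ and $n\ge n_0(p)$ has a subsequence along which the following holds for almost every $\gamma\in I$. The environments and the Poisson process (1.4) can be represented on one probability space, together with disjoint sets $T_1,T_2,\ldots\subset\mathcal V_n$, so that almost surely:*

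*(i) $|R(x,y)|\to\mathbf 1_{\{i=j\}}$ uniformly in $x\in T_i$, $y\in T_j$, for all $i,j$;*

*(ii) for all $0<s_1<\dots<s_k$ and all $j_1,\dots,j_k$,*
$$\mathcal P\big(X_n(t_ns_l)\in T_{j_l},\ l\le k\big)\to\mathcal P\big(Y(s_l)=j_l,\ l\le k\big). \tag{1.5}$$

The next lemma shows that the limit ages, and that it does not do so by an arcsine law.

**Lemma 1.4.** *Let $0<\alpha<a<1$.*

*(i) For each $v>0$, the random functions $\mathcal C(v\,\cdot,v\,\cdot)$ and $\mathcal C(\cdot,\cdot)$ have the same law.*

*(ii) The function $\bar{\mathcal C}(\rho)=\mathbb E\,\mathcal C(t,\rho t)$ tends to $1$ as $\rho\to0$ and to $0$ as $\rho\to\infty$.*

*(iii) There is no $\alpha'\in(0,1)$ such that $\bar{\mathcal C}(\rho)=\mathrm{Asl}_{\alpha'}(1/(1+\rho))$ for almost all $\rho$.*

*(iv) For $t,s>0$, $\operatorname{Var}\mathcal C(t,s)>0$, and $\mathcal Q(t)>0$ almost surely.*

### 1.4. Key tools and strategy.

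We first state a criterion for convergence to a K process. It concerns any sequence of finite irreducible chains with reversible measures $\tau$, initial laws $\nu$ and time scales $t_n$. Most indices $n$ are omitted. We write $\langle f,g\rangle=\sum_xf(x)g(x)$ and $M=\tau/t_n$.

The conductance $c_e$ of an edge $e=\{x,y\}$ is $\tau(x)$ times the jump rate from $x$ to $y$. Given a positive measure $\pi$ of total mass $|\pi|$ and a number $\theta>0$, set
$$\mathcal E(f)=\sum_ec_e(\nabla_ef)^2,\qquad \mathcal E_\theta(f)=\mathcal E(f)+\theta\langle\pi,f^2\rangle .$$
The Green function $G$ is defined by $\mathcal E_\theta(G(\cdot,x),f)=f(x)$ for all $f$. For $W\ge0$ set
$$\Lambda(W)=\min_h\big\{\mathcal E_\theta(h)+\langle W,(1-h)^2\rangle\big\}, \tag{1.6}$$
and set $\chi(\nu)=\sum_x\nu(x)^2/\pi(x)$.

The conditions below involve a normalization $\psi=\psi_n>0$, disjoint sets $T_j=T_{j,n}$, and a fixed sequence $(\xi_j,\Delta_j)$ satisfying (1.3).

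**Condition (A0).** There is $\Theta=\Theta_n$ such that $\min_{k\in\mathbb R}\langle\pi,(f-k)^2\rangle\le\Theta\,\mathcal E(f)$ for all $f$, and
$$\theta\,\Theta\,\Big(1+\max_x\log\frac{|\pi|}{\pi(x)}\Big)\to0,\qquad \frac{\chi(\nu)\psi}{\theta}\to0 .$$

**Condition (A1).** For all $i,j$, we have $M(T_j)/\psi\to\xi_j\Delta_j$, and $\psi G(x,y)\to\mathbf 1_{\{i=j\}}/\xi_j$ uniformly in $x\in T_i$, $y\in T_j$.

**Condition (A2).** $\displaystyle\lim_{J\to\infty}\limsup_{n\to\infty}\psi^{-1}\Lambda\big(M\mathbf 1_{(T_1\cup\dots\cup T_J)^c}\big)=0$.

**Theorem 1.5.** *Conditions (A0), (A1) and (A2) imply (1.5).*

The difficulty lies in (A1). It asks for the capacities $1/G(x,x)$ of the traps up to a factor $1+o(1)$. We can estimate them only up to a factor $e^{\varepsilon n}$, and we do not know a priori where their bottlenecks lie.

We therefore do not compute the capacities. We determine their joint law with the depths from two Gaussian integrations by parts.

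- Raising $V$ near a trap increases its mass and leaves its capacity almost unchanged.
- Raising $U$ increases both by the same factor, provided that the bottleneck is close to the trap.

A distant bottleneck creates an error term of a definite sign. The integral of this term over $\gamma$ is controlled by estimates at exponential precision, so the term is small for most $\gamma$. What remains are two families of Ghirlanda–Guerra identities, and they characterize (1.4).

Several ingredients are borrowed. The comparison with a fast chain comes from [MM, CW], and our truncated measure $\pi$ is modelled on [CW]. Cyclic families of paths were used for the REM in [FIKP], and first moment bounds on tuples of configurations at large $p$ in [GJK]. The identities of [GG], and the derivation of Poisson–Dirichlet weights from them [T], are classical in equilibrium. Theorem 1.5 is in the spirit of the resolvent approach to metastability [LMS].

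Section 2 treats the landscape and Section 3 the associated electrical network. Section 4 contains the integrations by parts. Section 5 identifies the limit and proves the main results. Section 6, which is independent of Sections 2–5, proves Theorem 1.5 and Lemma 1.4.

## 2. Properties of the landscape.

Fix a compact interval $I\subset(\gamma_1,\gamma_2)$. Constants $C,c$ and those in $O(\cdot)$ depend only on $\beta,\kappa,I$. Note that $u<\beta\kappa<1/\sqrt2$ and $\kappa<1$.

Fix a small $\eta>0$ and set $\varepsilon=\eta^{13}$. Define
$$B(x)=\{z:R(x,z)\ge1-\delta\},\qquad N(x)=\{z:|R(x,z)|\ge1-2\delta\},$$
where $0<\delta\le\varepsilon^2$ is so small that $(n+1)|N(x)|\le e^{\varepsilon^2n/8}$ for large $n$. Both $1-R$ and $1-|R|$ satisfy the triangle inequality. We write dist for the Hamming distance.

Set $m=\lceil16/\varepsilon^2\rceil$, $\ell=\lfloor\delta n/(30m)\rfloor$ and $d=m\ell$. We take $p$ so large that
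$$\big(1-\delta/(20m)\big)^p\le1/(4m). \tag{2.1}$$
Then $(1-2\ell/n)^p\le1/(4m)$ for large $n$, and $(1-\delta/2)^p\le\varepsilon$.

In Sections 2–4, $\eta$ and $p$ are fixed. The symbol $o(1)$ and the words "with high probability" refer to $n\to\infty$, uniformly in $\gamma\in I$.

**Lemma 2.1.** *With high probability the following hold for all $x$.*

*(i) $U(x)^2+V(x)^2\le(\beta_c^2+\varepsilon)n^2$, and $|U(z)-U(x)|\le C\varepsilon n$ for $z\in N(x)$.*

*(ii) Some $z$ with $\operatorname{dist}(x,z)\le d$ has $V(z)\ge-\varepsilon n$.*

*(iii) For some $1\le i\le m$, $V\le\varepsilon n$ on the sphere of radius $i\ell$ around $x$.*

*(iv) If $d\le\operatorname{dist}(x,y)\le11d$, there is a geodesic from $x$ to $y$ along which*
$$V\ge V(x)\wedge0+V(y)\wedge0-\varepsilon n .$$

The second lemma locates the traps that matter at time $t_n$. Let $\mathcal D$ be the set of $x$ such that
$$|U(x)-un|\le\eta n,\qquad |V(x)-\gamma n|\le\eta n,\qquad \max_{z\in N(x)}|V(z)-R(x,z)^pV(x)|\le\eta n .$$
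Set $\bar w(x)=\exp\{\beta\kappa U(x)+\beta\min(V(x)-\gamma n,0)\}$.

**Lemma 2.2.** *With high probability the following hold.*

*(i) Some $x^*$ satisfies $|U(x^*)-un|\le\eta^3n$, $|V(x^*)-\gamma n|\le\eta^3n$, and $V\le(\gamma+C\eta^3)n$ on $N(x^*)$.*

*(ii) $\sum_x\bar w(x)\le e^{(\beta\kappa u+\eta)n}$ and $\sum_{x\notin\mathcal D}\bar w(x)\le e^{(\beta\kappa u-\eta^2/4)n}$.*

*(iii) If $x,y\in\mathcal D$ and $y\notin N(x)$, then $R(x,y)^2\le C\eta$.*

**Proof of Lemma 2.1:** The first part of (i) is a union bound, since $\mathbb P(U(x)^2+V(x)^2>v^2n^2)=e^{-v^2n/2}$. The second holds when the matrix $(g_{ij})$ has norm at most $3\sqrt n$, because $U$ is even and $\sqrt\delta\le\varepsilon$.

For the rest we use one fact. Suppose that $m$ centered jointly Gaussian variables have variances at most $n$ and covariances at most $n/m$. Their sum has variance at most $2mn$. Hence
$$\mathbb P(\text{all are}\ge\varepsilon n)=\mathbb P(\text{all are}\le-\varepsilon n)\le e^{-m\varepsilon^2n/4}\le e^{-4n}. \tag{2.2}$$
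All overlaps below are positive. By (2.1), values of $V$ at points at distance at least $\ell$ thus have covariance in $[0,n/(4m)]$.

For (ii), apply (2.2) to the $m$ points obtained from $x$ by flipping one of $m$ disjoint blocks of size $\ell$.

For (iii), apply (2.2) to one point on each sphere. The union bound gives $2^ne^{m\varepsilon^2n/8}e^{-m\varepsilon^2n/4}\le2^ne^{-2n}$.

For (iv), split the coordinates where $x$ and $y$ differ into blocks $I_1,\dots,I_m$ of size at least $\ell$, indexed cyclically. Path $i$ flips $I_i,I_{i+1},\dots,I_{i-1}$ in this order. Call a point $z$ of path $i$ *early* if it has flipped only coordinates of $I_i$. Call it *late* if it has flipped all blocks other than $I_{i-1}$. Set
$$\widetilde V(z)=\begin{cases}V(z)-R(x,z)^pV(x)&\text{if $z$ is early},\\ V(z)-R(y,z)^pV(y)&\text{if $z$ is late},\\ V(z)&\text{otherwise.}\end{cases}$$
These variables have variance at most $n$. Let $z$ and $z'$ lie on paths $i\ne j$.

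- If both are early, then $R(z,z')=R(x,z)+R(x,z')-1\le R(x,z)R(x,z')$, so the covariance is nonpositive. The same holds if both are late.
- If $z$ is early and $z'$ is not, then each of $z,x$ differs from each of $z',y$ on all of $I_j$.
- If $z$ is late and $z'$ is not, then each of $z,y$ differs from each of $z',x$ on all of $I_{j-1}$.
- If neither point is early or late, then $z$ has flipped all of $I_i$ and none of $I_{i-1}$. The point $z'$ has flipped all of $I_{i-1}$ or none of $I_i$. Thus $\operatorname{dist}(z,z')\ge\ell$.

In every case the covariance is at most $n/m$. The probability that, for some $x,y$, each path contains a point with $\widetilde V<-\varepsilon n$ is therefore at most $4^n(n+1)^me^{-4n}$. A path without such a point satisfies (iv). $\square$

**Proof of Lemma 2.2:** Let $K=uU+\gamma V$. Its variance is $\beta_c^2n$. If $|R(x,y)|=q<1-2\delta$, the covariance of $K(x)$ and $K(y)$ is at most $(u^2q^2+2\varepsilon)n$. There are at most $2\cdot4^ne^{-q^2n/2}$ such pairs.

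Apply the Gaussian tail bound to $K(x)+K(y)$. For $0<v<1$, the expected number of these pairs with both values at least $(1-v)\beta_c^2n$ is at most
$$2\exp\big\{n\big[2v\beta_c^2+2\varepsilon-(\tfrac12-u^2)q^2\big]\big\}. \tag{2.3}$$
Points of $\mathcal D$ satisfy this lower bound on $K$ with $v=C\eta$. Since $u^2<\beta^2\kappa^2<\frac12$, (iii) follows.

For (i), take a maximal set of points with mutual overlaps $|R|<1-2\delta$. It has at least $2^ne^{-\varepsilon n}$ elements. Let $\mathcal N$ count those with $K\ge(1-2\varepsilon)\beta_c^2n$. For large $n$ we have $\mathbb E\mathcal N\ge1$, and (2.3) gives $\mathbb E\mathcal N^2\le\mathbb E\mathcal N+e^{C\varepsilon n}$. Hence $\mathbb P(\mathcal N>0)\ge e^{-C\varepsilon n}$.

Gaussian concentration states that $\mathbb P(|\max K-\mathbb E\max K|>vn)\le2e^{-v^2n/(2\beta_c^2)}$. It follows that $\max K\ge(\beta_c^2-C\sqrt\varepsilon)n$ with high probability. At a maximizer $x^*$, Lemma 2.1(i) gives
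$$\big(U(x^*)/n-u\big)^2+\big(V(x^*)/n-\gamma\big)^2\le C\sqrt\varepsilon\le\eta^6 .$$
On $N(x^*)$ we have $U\ge(u-2\eta^3)n$. Lemma 2.1(i) then gives the bound on $V$.

For (ii) we use the moment of order $a<1$. Since $a\beta>\gamma$, we have $\bar w(x)^a\le e^{K(x)-\gamma^2n}$. Moreover
$$2^n\,\mathbb E\,e^{K(x)-\gamma^2n}=e^{u^2n}=e^{a\beta\kappa un}.$$
Under the law tilted by $e^{K(x)}$, the variables $U(x)$ and $V(x)$ have means $un$ and $\gamma n$. The variables $V(z)-R(x,z)^pV(x)$ remain centered, with variance at most $n$. So $x\notin\mathcal D$ has tilted probability at most $e^{-\eta^2n/3}$. Now use $(\sum\bar w)^a\le\sum\bar w^a$ and Markov's inequality. $\square$

## 3. The fast chain: some estimates.

For both dynamics, an edge $e=\{x,y\}$ satisfies $\frac12(\tau(x)\wedge\tau(y))\le c_e\le\tau(x)\wedge\tau(y)$. The *fast chain* has these conductances and the reversible measure
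$$\pi(x)=\exp\{\beta\kappa U(x)+\beta(V(x)\wedge0)\}.$$

**Proposition 3.1.** *There is a constant $C_1$ such that, with high probability, for all $f$,*
$$\min_{k\in\mathbb R}\langle\pi,(f-k)^2\rangle\le\Theta\,\mathcal E(f),\qquad \Theta=e^{C_1\varepsilon n}. \tag{3.1}$$

**Proof:** We use Theorem 1 of [EKZ]. For a probability measure $\nu_0\propto e^{\langle x,Jx\rangle/2}$ on $\mathcal V_n$ with $0\preceq J\prec\mathrm{Id}$, it states that
$$(1-\|J\|)\operatorname{Var}_{\nu_0}f\le\sum_{\{x,y\}\text{ edge}}\frac{\nu_0(x)\nu_0(y)}{\nu_0(x)+\nu_0(y)}(f(x)-f(y))^2 .$$
With high probability the spectrum of $\beta\kappa n^{-1/2}(g_{ij}+g_{ji})$ lies in an interval of length $4\sqrt2\beta\kappa+o(1)<1$. Adding a multiple of the identity does not change the measure. So $\pi_0=e^{\beta\kappa U}$ satisfies
$$\min_k\langle\pi_0,(f-k)^2\rangle\le C\sum_{\operatorname{dist}(x,y)=1}\pi_0(x)(f(x)-f(y))^2 . \tag{3.2}$$

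By Lemma 2.1(ii), each $x$ has points $\hat x$ and $\check x$ with $V\ge-\varepsilon n$, at distances from $x$ in $[d,3d]$ and $[5d,7d]$ respectively. Let $y$ be a neighbor of $x$. Lemma 2.1(iv) applies to the pairs $(x,\hat x)$, $(\hat x,\check x)$ and $(\hat y,\check x)$.

The three geodesics stay within distance $15d$ of $x$, hence in $B(x)$. Conductances are at least $\pi(x)e^{-C\varepsilon n}$ on the first, and at least $\pi_0(x)e^{-C\varepsilon n}$ on the other two. Let $\mathcal E^x$ be the part of $\mathcal E$ carried by edges in $B(x)$. By Cauchy–Schwarz,
$$\pi(x)(f(x)-f(\hat x))^2+\pi_0(x)(f(\hat x)-f(\hat y))^2\le e^{C\varepsilon n}\mathcal E^x(f).$$
Apply (3.2) to $x\mapsto f(\hat x)$. Since $\pi\le\pi_0$ and $\sum_x\mathcal E^x\le e^{\varepsilon n}\mathcal E$, (3.1) follows. $\square$

When $p$ is even, $\tau(x)=\tau(-x)$. In this case we identify $x$ with $-x$ from now on, and replace $R$ by $|R|$. The dynamics projects to the quotient, and $\mathcal C_n,\mathcal Q_n$ are unchanged. The preceding results pass to the quotient; for (3.1), restrict to even functions.

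Set $\theta=e^{-(C_1+1)\varepsilon n}$. We view $\mathcal E_\theta$ as the energy of a network with an extra vertex $\partial$, where functions vanish. Each $z$ is joined to $\partial$ by an edge of conductance $\theta\pi(z)$. Define
$$\operatorname{cap}(x)=\frac1{G(x,x)}=\min\{\mathcal E_\theta(h):h(x)=1\},\qquad Z(x)=\tau(B(x)),$$
$$\Delta(x)=\frac{Z(x)}{t_n\operatorname{cap}(x)},\qquad b(x)=\frac1{1+\Delta(x)},\qquad w(x)=M(x)b(x),\qquad\psi=\sum_xw(x),\qquad\mu=\frac w\psi .$$

Let $\Omega_\gamma$ be the event on which Lemmata 2.1 and 2.2 and (3.1) hold, and on which $\{U\wedge V\ge-\varepsilon n\}$ has uniform measure at least $1-1/n$. It has high probability, and we work on it until the end of this section.

**Lemma 3.2.** *For all $x$, $\theta\pi(x)\le\operatorname{cap}(x)\le e^{\beta\kappa U(x)+C\varepsilon n}$. Moreover*
$$\log\psi=(\beta\kappa u+O(\eta))n,\qquad \sum_{x\notin\mathcal D}w(x)\le\sum_{x\notin\mathcal D}M(x)\wedge\operatorname{cap}(x)=o(\psi). \tag{3.3}$$

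**Proof:** The lower bound on $\operatorname{cap}(x)$ comes from the edge $\{x,\partial\}$. For the upper bound, test with the indicator of the open ball bounded by the sphere of Lemma 2.1(iii).

Since $Z(x)\ge\tau(x)$, it follows that $w\le M\wedge\operatorname{cap}\le e^{C\varepsilon n}\bar w$. On the other hand, Lemma 2.2(i) gives
$$w(x^*)\ge\tfrac12\min\Big\{M(x^*),\ \operatorname{cap}(x^*)\frac{\tau(x^*)}{Z(x^*)}\Big\}\ge e^{(\beta\kappa u-C\eta^3)n}.$$
Lemma 2.2(ii) now yields (3.3). $\square$

The bottleneck of a point $y$ is described by
$$\omega_y(e)=\operatorname{cap}(y)\,c_e\,\big(\nabla_eG(\cdot,y)\big)^2 .$$
This is a probability measure on the edges of the network. By the variational formula for the capacity,
$$\frac{\partial\log\operatorname{cap}(y)}{\partial\log c_e}=\omega_y(e). \tag{3.4}$$

For an edge of the cube let $m_e(z)=\partial\log c_e/\partial\log\tau(z)$. Almost surely this is a well defined probability measure on the two endpoints. For $e=\{z,\partial\}$ let $m_e$ be the unit mass at $z$. Set
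$$r(x,y)=\sum_e\omega_y(e)\sum_zm_e(z)R(x,z)^2\in[0,1],\qquad r(x)=r(x,x).$$
Thus $r(x)$ is close to $1$ when the bottleneck of $x$ is close to $\pm x$.

Finally set $\eta'=16\eta/\gamma_1$ and $T(x)=\{z:R(x,z)^p>1-\eta'\}$. Write $x\sim y$ if $y\in N(x)$. Let $E(x)$ consist of the cube edges having an endpoint $z$ with $|R(x,z)|^p>\eta'$, and of the edges $\{z,\partial\}$ with $R(x,z)^p<-\eta'$.

**Lemma 3.3.** *The following hold uniformly in $x,y\in\mathcal D$.*

*(i) If $x\sim y$ then $y\in T(x)$. The relation $\sim$ is an equivalence on $\mathcal D$.*

*(ii) For $z\in T(x)$, we have $Z(z)=(1+o(1))\tau(T(x))$ and $\max_{z'}|G(z,z')-G(x,z')|=o(G(x,x))$.*

*(iii) $\omega_y(E(x))=o(1)$.*

*(iv) If $x\sim y$ then $r(x,y)=r(x)+o(1)$. Otherwise $r(x,y)\le1-r(y)+C\sqrt\eta$, and*
$$\frac{G(x,y)}{\sqrt{G(x,x)G(y,y)}}\le\sqrt{3(1-r(x))}+\sqrt{3(1-r(y))}. \tag{3.5}$$

**Proof:** We have $\eta'V(x)\ge8\eta n$. For $z\in N(x)$, the definition of $\mathcal D$ therefore gives
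$$z\notin T(x)\ \Rightarrow\ V(z)\le V(x)-7\eta n,\qquad\qquad \pm R(x,z)^p\ge\eta'/2\ \Rightarrow\ \pm V(z)\ge3\eta n. \tag{3.6}$$
By (2.1), $|R(x,z)|^p\ge\eta'/2$ implies $|R(x,z)|\ge1-\delta/2$.

(i) Since $V(y)\ge V(x)-2\eta n$, (3.6) gives $y\in T(x)$. Then $R(x,y)\ge1-\delta/2$, and transitivity follows from the triangle inequality.

(ii) We have $T(x)\subset B(z)\subset N(x)$, and $\tau(N(x)\setminus T(x))=o(\tau(x))$ by (3.6). This proves the first claim.

The function $G(\cdot,z')$ is the potential of a unit current from $z'$ to $\partial$. This current has no cycles, so it is at most $1$ on each edge. A geodesic from $x$ to $z$ stays in $T(x)$. By (3.6) and Lemma 3.2, its conductances are at least $e^{2\beta\eta n}\operatorname{cap}(x)$. The potential therefore varies along it by at most $ne^{-2\beta\eta n}G(x,x)$.

(iii) The bound on the current, together with $0\le G(\cdot,y)\le G(y,y)$, gives
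$$\omega_y(e)\le\min\{\operatorname{cap}(y)/c_e,\ c_e/\operatorname{cap}(y)\}.$$
Let $e\in E(x)$. For large $n$, the second part of (3.6) applies with the same sign at all endpoints of $e$ in the cube. For an edge to $\partial$ this sign is negative. At these endpoints $|U-U(y)|\le(2\eta+C\varepsilon)n$. Since $\kappa<1$, Lemma 3.2 shows that one of the two ratios is at most $e^{-\beta\eta n/2}$. Finally $|E(x)|\le e^{\varepsilon n}$.

(iv) The vectors $v_y(e)=\sqrt{\operatorname{cap}(y)c_e}\,\nabla_eG(\cdot,y)$ have unit norm and satisfy $v_y^2=\omega_y$. The inner product of $v_x$ and $v_y$ is the left side of (3.5). If $x\sim y$, it is $1+o(1)$ by (i) and (ii). Then $\|\omega_x-\omega_y\|_1=o(1)$, which gives the first claim.

If $x\not\sim y$, Lemma 2.2(iii) gives, for all $z$,
$$R(x,z)^2+R(y,z)^2\le1+|R(x,y)|\le1+C\sqrt\eta\le\tfrac43 .$$
This proves the bound on $r(x,y)$. Let $A$ be the set of edges with $\sum_zm_e(z)R(x,z)^2>\frac23$. Markov's inequality gives $\omega_x(A^c)\le3(1-r(x))$ and $\omega_y(A)\le3(1-r(y))$. Cauchy–Schwarz on $A^c$ and on $A$ gives (3.5). $\square$

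In each class of $\sim$ in $\mathcal D$, choose a point $x_j$ that maximizes $r$, and set $T_j=T(x_j)$. These *traps* are disjoint and cover $\mathcal D$. We number them so that $\mu_j=\mu(T_j)$ is nonincreasing, and set $\mu_j=0$ beyond the last trap. By Lemma 3.3(ii),
$$\Delta(z)=(1+o(1))\Delta(x_j)\ \text{ on }T_j,\qquad 
\psi\mu_j=(1+o(1))\frac{M(T_j)}{1+\Delta(x_j)}=(1+o(1))\frac{\operatorname{cap}(x_j)\Delta(x_j)}{1+\Delta(x_j)}. \tag{3.7}$$

## 4. Preparations to the verification of Conditions (A1) and (A2).

Let $x^1,x^2,\dots$ be independent samples from $\mu$. We write $\mathbf E$ for the average over both these samples and the environment. Set $s(x)=\log\Delta(x)$, and abbreviate
$$s_i=s(x^i),\qquad b_i=b(x^i)=\frac1{1+e^{s_i}},\qquad r_i=r(x^i),\qquad \iota_{ij}=\mathbf 1_{\{x^i\sim x^j\}}.$$
The main result of this section says that, on most time scales, bottlenecks are close to their traps.

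**Proposition 4.1.** *For large $n$, $\displaystyle\int_I\mathbf E\big[b_1(1-b_1)(1-r_1)\big]\,d\gamma\le C\eta$.*

Let $D^V_x$ be the derivative with respect to the field $V$ in the direction $R(x,\cdot)^p/\beta$. Let $D_x^U$ be the derivative with respect to $U$ in the direction $R(x,\cdot)^2/(\beta\kappa)$. The proof rests on two lemmata.

**Lemma 4.2.** *Almost surely, both derivatives of $s(y)$ and of $\log w(y)$ are bounded by $3$, for all $x,y$. On $\Omega_\gamma$, let $x,y\in\mathcal D$ and $\iota=\mathbf 1_{\{x\sim y\}}$. For large $n$, up to errors $O(\eta)$,*
$$D_x^Vs(y)=\iota,\qquad D_x^V\log w(y)=b(y)\iota,$$
$$D_x^Us(y)=\iota-r(x,y),\qquad D_x^U\log w(y)=b(y)\iota+(1-b(y))r(x,y).$$

A *test function* is a function $F$ of $(\iota_{ij})_{i,j\le k}$ and $(s_i)_{i\le k}$ that is bounded and $C^1$ in the $s_i$, with bounded gradient.

**Lemma 4.3.** *For a test function $F$ and large $n$,*
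$$\alpha\,\mathbf EF=\mathbf E\Big[D^V_{x^1}F+F\Big(\sum_{i\le k}D^V_{x^1}\log w(x^i)-k\,D^V_{x^1}\log w(x^{k+1})\Big)\Big]+O_F(\eta). \tag{4.1}$$
*The same holds with $(\alpha,D^V)$ replaced by $(a,D^U)$.*

**Proof of Lemma 4.2:** For either derivative,
$$Ds=D\log Z-D\log\operatorname{cap},\qquad D\log w=D\log\tau-(1-b)Ds .$$
The derivatives of $\log\tau$, $\log Z$ and $\log\operatorname{cap}$ are bounded by $1$; for the last, use (3.4). This proves the first claim.

The derivatives of $\log\tau(y)$ and $\log Z(y)$ are averages of $R(x,\cdot)^p$ or $R(x,\cdot)^2$ over $B(y)$. If $x\sim y$, all but $o(1)$ of the weight lies on $T(x)$, by Lemma 3.3(i),(ii). If $x\not\sim y$, then $R(x,\cdot)^2\le C\eta$ on $B(y)$. So all four derivatives equal $\iota+O(\eta)$.

By (3.4), $D_x^U\log\operatorname{cap}(y)=r(x,y)$.

Finally, $D_x^V\log c_e$ equals $\sum_zm_e(z)R(x,z)^p$ for a cube edge. For $e=\{z,\partial\}$ it equals $R(x,z)^p\mathbf 1_{\{V(z)<0\}}$, which vanishes when $R(x,z)^p>\eta'$, by (3.6). Thus $|D_x^V\log c_e|\le\eta'$ outside $E(x)$. Lemma 3.3(iii) and (3.4) give $D_x^V\log\operatorname{cap}(y)=O(\eta)$. $\square$

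**Proof of Lemma 4.3:** For fixed points $x^1,\dots,x^k$, the quantity $\Phi=F\prod_i\mu(x^i)$ is a bounded Lipschitz function of $(U,V)$. It is $C^1$ outside the null event where $V$ vanishes somewhere or two neighbors have equal weights. Gaussian integration by parts gives
$$\mathbb E\Big[\frac{V(x^1)}{\beta n}\Phi\Big]=\mathbb E\,D^V_{x^1}\Phi,\qquad \mathbb E\Big[\frac{U(x^1)}{\beta\kappa n}\Phi\Big]=\mathbb E\,D^U_{x^1}\Phi .$$
Summing over the points, the right sides become the expectations in (4.1).

On $\mathcal D$, the factors multiplying $\Phi$ on the left equal $\alpha+O(\eta)$ and $a+O(\eta)$. By (3.3), $x^1\notin\mathcal D$ has probability $o(1)$. Its contribution is $o(1)$ because $\max|U|/n$ and $\max|V|/n$ are bounded in $L^2$. $\square$

**Proof of Proposition 4.1:** With probability $1-o(1)$, the event $\Omega_\gamma$ holds and the samples lie in $\mathcal D$. As all derivatives are bounded, we may insert Lemma 4.2 into Lemma 4.3.

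Take $F=\varphi(s_1)$ with $\varphi\ge0$. If $x^1\sim x^2$, then $b_2=b_1+o(1)$. So the identity for $V$ reads
$$\alpha\,\mathbf E\varphi(s_1)=\mathbf E\big[\varphi'(s_1)+\varphi(s_1)b_1(1-\iota_{12})\big]+O_\varphi(\eta). \tag{4.2}$$

For $U$, set $\sigma_1=b_1+(1-b_1)r_1\le1$. Up to $O(\eta)$ we have
$$D^U_{x^1}\log w(x^1)=\sigma_1,\qquad D^U_{x^1}\log w(x^2)\ge\sigma_1\iota_{12}.$$
The inequality uses Lemma 3.3(iv) when $x^1\sim x^2$, and $r(x^1,x^2)\ge0$ otherwise. Hence
$$a\,\mathbf E\varphi(s_1)\le\mathbf E\big[\varphi'(s_1)(1-r_1)+\varphi(s_1)(1-\iota_{12})\big]+O_\varphi(\eta). \tag{4.3}$$

Take $\varphi=1$ in (4.2), which gives $\mathbf E[b_1(1-\iota_{12})]=\alpha+O(\eta)$. Then take $\varphi(s)=1/(1+e^s)$ in (4.3). We obtain
$$\mathbf E\big[b_1(1-b_1)(1-r_1)\big]\le\alpha-a\,\mathbf Eb_1+O(\eta). \tag{4.4}$$

The quantities $Z$ and $\operatorname{cap}$ do not depend on $\gamma$. Hence $\partial_\gamma\log\psi=-\beta n\langle\mu,b\rangle$. Write $I=[\gamma',\gamma'']$ and apply (3.3) at both endpoints. Since $0\le b\le1$, this gives
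$$\int_I\mathbf Eb_1\,d\gamma=\kappa\big(u(\gamma')-u(\gamma'')\big)+O(\eta)=\int_I\frac\alpha a\,d\gamma+O(\eta).$$
The last step uses $-\kappa\,du/d\gamma=\kappa\gamma/u=\alpha/a$. Divide (4.4) by $a$ and integrate over $I$. $\square$

## 5. Condensed scales.

Choose $\eta=\eta(p)\to0$ so slowly that (2.1) holds. Then choose $n_0(p)$ so large that, for $n\ge n_0(p)$:

- all statements of Sections 2–4 apply;
- all their $o(1)$ terms are at most $\eta$;
- $ne^{-\varepsilon n}\le\eta$.

Consider a sequence of pairs $(p,n)$ with $p\to\infty$ and $n\ge n_0(p)$. By Proposition 4.1 it has a subsequence along which, for almost every $\gamma\in I$,
$$\mathbf E\big[b_1(1-b_1)(1-r_1)\big]\to0. \tag{5.1}$$
Fix such a $\gamma$. Limits are taken along this subsequence from now on.

### 5.1. Weights and depths of the traps.

Let $\mathrm{PD}(a)$ be the law of the ranked and normalized points of a Poisson process with intensity $v^{-1-a}dv$. We use three facts from [P, Chapters 2–4].

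- Sampling from a $\mathrm{PD}(a)$ sequence yields the Chinese restaurant partition of $\mathbb N$. In it, $k+1$ joins a given block of size $k'$ with conditional probability $(k'-a)/k$.
- The ranked weights are the ranked frequencies of the blocks.
- The law of the partition depends continuously on the law of the ranked weights, in the product topology.

Let $g$ be the probability density on $\mathbb R$ proportional to
$$e^{-\alpha s}\Big(\frac{e^s}{1+e^s}\Big)^a .$$

**Proposition 5.1.** *The sequence $(\mu_j,s(x_j),r(x_j))_{j\ge1}$ converges in law to $(\bar\mu_j,\bar s_j,1)_{j\ge1}$. Here $(\bar\mu_j)$ has law $\mathrm{PD}(a)$, and the $\bar s_j$ are i.i.d. with density $g$ and independent of $(\bar\mu_j)$.*

**Proof:** *Step 1: tightness of $s_1$.* Let $\varphi$ increase from $0$ on $(-\infty,L]$ to $1$ on $[3L,\infty)$, with $|\varphi'|\le1/L$. By (4.2),
$$\limsup\,\alpha\,\mathbf E\varphi(s_1)\le1/L+e^{-L}.$$
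Now apply (4.2) and (4.3) to $\varphi(-\,\cdot)$ and subtract. This gives
$$\limsup\,(a-\alpha)\,\mathbf E\varphi(-s_1)\le2/L+e^{-L}.$$
Since $0<\alpha<a$, $s_1$ is tight. Together with (5.1), this yields
$$\mathbf E[1-r_1]\to0. \tag{5.2}$$

*Step 2: the limiting identities.* By (5.2) and Lemma 3.3(iv), $r(x^1,x^i)-\iota_{1i}\to0$ in mean for each $i$. By Lemma 4.2, $D^U_{x^1}s(x^i)$ and $D^U_{x^1}\log w(x^i)-\iota_{1i}$ also tend to $0$ in mean.

Consider any subsequential limit in law of $((\iota_{ij}),(s_i))$. By Lemma 3.3(i) and (3.7), it is an exchangeable partition of $\mathbb N$ with one real mark on each block. Let $k_1$ be the size of the block of $1$ within $\{1,\dots,k\}$. Let $\partial F=\sum_{i\le k}\iota_{1i}\,\partial F/\partial s_i$ be the derivative in the mark of this block. The two identities of Lemma 4.3 become
$$a\,\mathbf EF=\mathbf E\big[F\,(k_1-k\,\iota_{1,k+1})\big], \tag{5.3}$$
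$$\alpha\,\mathbf EF=\mathbf E\,\partial F+\mathbf E\big[Fb_1(k_1-k\,\iota_{1,k+1})\big]=\mathbf E\big[\partial F+a\,b_1F\big]. \tag{5.4}$$
The last equality is (5.3) applied to $Fb_1$. By exchangeability, both identities hold for every block.

*Step 3: identification.* Identity (5.3) is the Chinese restaurant rule with parameter $a$.

Next fix a partition of $\{1,\dots,k\}$ with $l$ blocks, and call their marks $z_1,\dots,z_l$. In (5.4), take $F=\phi(z)/\prod_ig(z_i)$ on this partition and $F=0$ on the others, with $\phi$ smooth and compactly supported. Since
$$(\log g)'(s)=\frac a{1+e^s}-\alpha,$$
we find that $\partial_i\phi(z)/\prod_jg(z_j)$ has zero mean on this partition, for every $i$. Thus the law of $z$, divided by $\prod_jg(z_j)$, has zero distributional gradient. It is therefore a multiple of Lebesgue measure. So, given the partition, the marks are i.i.d. with density $g$.

*Step 4: the ranked weights.* Take a further subsequence along which $(\mu_j,s(x_j))_j$ converges in law in the compact space $([0,1]\times[-\infty,\infty])^{\mathbb N}$. With probability tending to one, two samples satisfy $x^i\sim x^j$ exactly when they lie in the same trap. By Step 3 and the facts recalled above, the limiting weights have law $\mathrm{PD}(a)$. In particular they are positive and distinct, and they sum to one.

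Since no mass is lost, the marked partition of Step 2 is obtained by sampling from the limiting marked weights. The latter can be read off from the former by the law of large numbers. So they have the stated law.

Finally, the choice of $x_j$ gives $\mu(T_j\cap\mathcal D)(1-r(x_j))\le\langle\mu,1-r\rangle$. By (5.2), $r(x_j)\to1$ in probability. $\square$

### 5.2. Proofs of the results of Section 1.

**Proof of Proposition 1.3:** Set $\Delta_j=e^{\bar s_j}$ and $\xi_j=\bar\mu_j(1+\Delta_j)/\Delta_j$. The map
$$(\xi,\Delta)\mapsto(v,s)=\Big(\frac{\xi\Delta}{1+\Delta},\ \log\Delta\Big)$$
sends the intensity (1.4) to a multiple of $v^{-1-a}dv\,g(s)ds$. Hence $(\xi_j,\Delta_j)$ is distributed as the Poisson process (1.4), up to a common random factor on the $\xi_j$. This factor does not affect $Y$.

By Skorohod's theorem we may assume that the convergence of Proposition 5.1 is almost sure, and that $\Omega_\gamma$ holds eventually. To carry the environments along, sample them from their conditional laws given these variables. We now check the conditions of Theorem 1.5.

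*Condition (A0).* Let $\nu$ be the uniform law conditioned on $\{U\wedge V\ge-\varepsilon n\}$. It is within $1/n$ of the uniform law in total variation, so we may start from it. We have $\theta\Theta=e^{-\varepsilon n}$, and $\log(|\pi|/\pi(x))\le Cn$ by Lemma 2.1(i). Also
$$\chi(\nu)\psi/\theta\le2^{-n}e^{(\beta\kappa u+C\eta)n}\to0,$$
since $\beta\kappa u<\frac12<\log2$.

*Condition (A1).* By (3.7), $M(T_j)/\psi\to\xi_j\Delta_j$ and $\operatorname{cap}(x_j)/\psi\to\xi_j$. For $i\ne j$, (3.5) and $r(x_i),r(x_j)\to1$ give $\psi G(x_i,x_j)\to0$. Lemma 3.3(ii) extends these limits to $T_i\times T_j$.

*Condition (A2).* Taking $h=0$ in (1.6) gives $\Lambda(M\mathbf 1_{T_j})\le M(T_j)$. Taking $h=1\wedge\big(G(\cdot,x_j)/\min_{T_j}G(\cdot,x_j)\big)$ gives $\Lambda(M\mathbf 1_{T_j})\le2\operatorname{cap}(x_j)$. By (3.7), $\Lambda(M\mathbf 1_{T_j})\le5\psi\mu_j$ for all $j$.

In the same way $\Lambda(M\mathbf 1_{\{x\}})\le M(x)\wedge\operatorname{cap}(x)$. The functional $\Lambda$ is subadditive (see Section 6.1). Using (3.3),
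$$\psi^{-1}\Lambda\big(M\mathbf 1_{(T_1\cup\dots\cup T_J)^c}\big)\le5\Big(1-\sum_{j\le J}\mu_j\Big)+o(1).$$
Since $\sum_j\bar\mu_j=1$, (A2) holds.

Theorem 1.5 now gives (ii). Assertion (i) follows from Lemma 2.2(iii), since $R(x_j,\cdot)\ge1-\delta/2$ on $T_j$. For even $p$, take the preimages of the $T_j$ in the cube. $\square$

**Proof of Theorem 1.1:** The limits in (1.5) sum to one over the labels. So assertions (i) and (ii) of Proposition 1.3 imply $\mathcal C_n(t,s)\to\mathcal C(t,s)$ and $\mathcal Q_n(t)\to\mathcal Q(t)$ almost surely.

Suppose that the theorem fails. As the integrand is bounded, there are then a compact interval $I$ and a sequence with $p\to\infty$ and $n\ge n_0(p)$ along which the integral over $I$ stays away from $0$. Along the subsequence of Proposition 1.3, the integrand tends to $0$ almost everywhere on $I$. This contradicts dominated convergence. $\square$

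**Proof of Theorem 1.2:** The functions $\rho\mapsto\mathrm{Asl}_{\alpha'}(1/(1+\rho))$, together with the constants $0$ and $1$, form a compact subset of $L^1(e^{-\rho}d\rho)$. By Lemma 1.4, $\bar{\mathcal C}$ does not belong to it.

Hence the three quantities of the theorem, computed for the limit process, are positive for every $\gamma$. Choose $c$ so that they exceed $2c$ outside a set of measure $\epsilon/2$. By Theorem 1.1 and Fatou's lemma in $\rho$, the three quantities converge to their limits in $L^1(d\gamma)$ as $n\to\infty$ and then $p\to\infty$. Markov's inequality concludes the proof. $\square$

## 6. K processes.

For $\lambda>0$ set
$$b_j(\lambda)=\frac1{1+\lambda\Delta_j},\qquad\Psi(\lambda)=\sum_j\xi_j(1-b_j(\lambda)),\qquad w_j(\lambda)=\frac{\xi_j(1-b_j(\lambda))}{\Psi(\lambda)} .$$

By Kesten's theorem [Be, Section III.2], a driftless subordinator with infinite Lévy measure almost surely jumps strictly across any fixed level $t>0$. So $Y$ is almost surely defined and constant near $t$. In particular its finite-dimensional laws are continuous in the times.

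Let $\sigma_1,\sigma_2,\dots$ be independent exponential times of rates $\lambda_1,\lambda_2,\dots$. View $\sigma_1$ as the first point of a Poisson process on the time axis. A jump labelled $j$ contains a point of that process with probability $1-b_j(\lambda_1)$. Hence $Y(\sigma_1)$ has law $w(\lambda_1)$. By lack of memory, $Y(\sigma_1),Y(\sigma_1+\sigma_2),\dots$ is a Markov chain. Its transition from $j$ to $i$ over a time of rate $\lambda$ has probability
$$(1-b_j(\lambda))\mathbf 1_{\{i=j\}}+b_j(\lambda)w_i(\lambda). \tag{6.1}$$

### 6.1. Proof of Theorem 1.5.

Let $\zeta$ be the first ring of a clock that runs at rate $\theta\pi(x)/\tau(x)$ while $X_n$ is at $x$. Let $h_W$ be the minimizer in (1.6). The Euler–Lagrange equation gives
$$h_W=G\big(W(1-h_W)\big),\qquad\Lambda(W)=\langle W,1-h_W\rangle. \tag{6.2}$$
It also shows that $h_W(x)$ is the probability, starting from $x$, that a second clock of rate $W/\tau$ rings before $\zeta$.

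Thus $h_W$ is increasing and subadditive in $W$. By (6.2), $\Lambda$ is subadditive. By (1.6), $\Lambda$ is increasing and $\Lambda(\lambda W)\le(1\vee\lambda)\Lambda(W)$. By Cauchy–Schwarz,
$$h_W(x)^2\le G(x,x)\,\mathcal E_\theta(h_W)\le G(x,x)\Lambda(W). \tag{6.3}$$

Fix $\lambda>0$ and let $\sigma$ be an independent exponential time of rate $\lambda/t_n$. Write $h=h_{\lambda M}$ and $\Lambda=\Lambda(\lambda M)$. Then $h(x)=\mathcal P_x(\sigma<\zeta)$.

*Step 1. We have $\Lambda/\psi\to\Psi(\lambda)$. Uniformly in $x\in T_j$,*
$$h(x)\to1-b_j(\lambda),\qquad\mathcal P_x\big(\sigma<\zeta,\ X_n(\sigma)\notin T_j\big)\to0 .$$

Fix $J\ge j$. Let $W$ be the restriction of $\lambda M$ to $T_1\cup\dots\cup T_J$, and let $W'=\lambda M-W$. By (6.2) and (A1),
$$h_W=\lambda\Delta_j(1-\bar h_j)+o(1)\quad\text{on }T_j,$$
where $\bar h_j$ is the $M$-average of $h_W$ on $T_j$. Averaging this relation shows that $h_W\to1-b_j(\lambda)$ on $T_j$. Then (6.2) gives $\Lambda(W)/\psi\to\sum_{i\le J}\xi_i(1-b_i(\lambda))$.

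By (A2) and (6.3), both $\Lambda(W')/\psi$ and $\max_{T_j}h_{W'}$ vanish as $n\to\infty$ and then $J\to\infty$. Monotonicity and subadditivity give the first two claims. The last probability is at most
$$h_{W'}(x)+\lambda\sum_{i\le J,\,i\ne j}\ \sum_{y\in T_i}G(x,y)M(y),$$
and the sum tends to $0$ by (A1).

*Step 2. If $\chi(\nu')\psi/\theta\to0$, then $\mathcal P_{\nu'}(X_n(\sigma)\in T_j)\to w_j(\lambda)$.*

Let $f$ minimize $\mathcal E(f)+\lambda\langle M,f^2\rangle$ subject to $\langle\nu',f\rangle=1$, and let $\Lambda'$ be the minimum. The Euler–Lagrange equation is the resolvent equation. It shows that the law of $X_n(\sigma)$ is $\lambda Mf/\Lambda'$.

We have $\langle\nu',h\rangle^2\le\chi(\nu')\langle\pi,h^2\rangle\le\chi(\nu')\Lambda/\theta\to0$. Testing with a multiple of $1-h$ therefore gives $\Lambda'\le(1+o(1))\Lambda$.

Let $k$ be the $\pi$-average of $f$. By (A0),
$$(1-k)^2=\langle\nu',f-k\rangle^2\le\chi(\nu')\Theta\Lambda'\to0 .$$
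At the function $1-f/k$, the functional in (1.6) with $W=\lambda M$ is at most $k^{-2}(1+\theta\Theta)\Lambda'$. So $\Lambda'=(1+o(1))\Lambda$, and $1-f/k$ minimizes that functional up to $o(\psi)$. Since the functional is quadratic,
$$\lambda\big\langle M,(f/k-(1-h))^2\big\rangle=o(\psi).$$
As $M(T_j)=O(\psi)$, Cauchy–Schwarz and Step 1 give $\lambda\langle M\mathbf 1_{T_j},f\rangle/\Lambda'\to w_j(\lambda)$.

*Step 3. Uniformly in $x\in T_j$, $\mathcal P_x(X_n(\sigma)\in T_i)$ converges to (6.1).*

By a time change, $X_n(\zeta)$ is the position of the chain with rates $c_{\{x,y\}}/\pi(x)$ at an independent exponential time of rate $\theta$. At time $t$, that chain is within $(|\pi|/\pi(x))^{1/2}e^{-t/\Theta}$ of $\pi/|\pi|$ in total variation. By (A0), the law of $X_n(\zeta)$ is within $o(1)$ of $\pi/|\pi|$.

The event $\{\zeta<\sigma\}$ has probability tending to $b_j(\lambda)>0$. Conditionally on it, the law of $X_n(\zeta)$ is therefore within $o(1)$ of a law $\nu'\le C'\pi/|\pi|$, with $C'$ independent of $n$. Cauchy–Schwarz gives $1/|\pi|\le\chi(\nu)$, so $\chi(\nu')\le C'\chi(\nu)$.

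The strong Markov property at $\zeta$ and Step 2 give the second term of (6.1). Step 1 gives the first.

*Step 4. Inversion of the Laplace transforms.*

Let $P_s=e^{-sA}$ be the semigroup of $X_n(t_n\,\cdot)$, which is self-adjoint in $L^2(M)$. Let $\rho=\nu/M$. In terms of the time increments $s_1,\dots,s_k$, the left side of (1.5) equals
$$\big(P_{s_1}\rho,\ \mathbf 1_{T_{j_1}}P_{s_2}\mathbf 1_{T_{j_2}}\cdots P_{s_k}\mathbf 1_{T_{j_k}}\big)_{L^2(M)} .$$

Step 2 with $\lambda=1$ gives $(\rho,(1+A)^{-1}\rho)_{L^2(M)}=1/\Lambda'=O(1/\psi)$. By the spectral theorem, $\|P_s\rho\|$ and $\|AP_s\rho\|$ are $O(\psi^{-1/2})$, locally uniformly in $s>0$. Also $\|AP_s\|\le1/s$ and $\|\mathbf 1_{T_j}\|=O(\psi^{1/2})$.

These probabilities are therefore equi-Lipschitz on compact subsets of $(0,\infty)^k$. By Steps 2 and 3, their Laplace transforms converge to those of the corresponding probabilities for $Y$. The Arzelà–Ascoli theorem and uniqueness of Laplace transforms give (1.5). $\square$

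### 6.2. Proof of Lemma 1.4.

(i) The map $(\xi,\Delta)\mapsto(v^{-\alpha/a}\xi,v\Delta)$ preserves (1.4) and dilates the time of $Y$ by $v$. The same map shows that $\Psi(\lambda)$ has the law of $\lambda^{\alpha/a}\Psi(1)$.

(ii) By (i), $\bar{\mathcal C}(\rho)$ is the annealed probability that $Y(1/(1+\rho))=Y(1)$. It tends to $1$ as $\rho\to0$, because $Y$ is constant near $1$. It tends to $0$ as $\rho\to\infty$, because each label is first visited at a strictly positive time.

(iii) Let $\sigma$ and $\sigma'$ be independent exponential times of rates $1$ and $\lambda$. Let $L(\lambda)$ be the mean of $\bar{\mathcal C}(\sigma'/\sigma)$. By (6.1),
$$L(\lambda)=\mathbb E\sum_jw_j(1)\big[1-b_j(\lambda)+b_j(\lambda)w_j(\lambda)\big].$$

Suppose that $\bar{\mathcal C}$ is an arcsine law of index $\alpha'$. Then $\bar{\mathcal C}(\rho)\le C\rho^{-\alpha'}$ and $1-\bar{\mathcal C}(\rho)\le C\rho^{1-\alpha'}$. Here and below, constants may depend on $\alpha'$. Consequently
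$$L(\lambda)\le C\lambda^{\alpha'},\qquad1-L(\lambda)\le C\lambda^{\alpha'-1}. \tag{6.4}$$

First let $\lambda\le1$. Order the points by decreasing $w_j(1)$. By the change of variables in Section 5.2, the $\log\Delta_j$ are i.i.d. with density $g$ and independent of these weights. Hence
$$L(\lambda)\ge\tfrac12\int_{\log(1/\lambda)}^\infty g(s)\,ds\ge c\lambda^\alpha .$$
Letting $\lambda\to0$ in (6.4) forces $\alpha'\le\alpha$.

Now let $\lambda\ge1$. The number of Poisson points in the box
$$[\lambda^{\alpha/a},2\lambda^{\alpha/a}]\times[1/\lambda,2/\lambda]$$
has a law that does not depend on $\lambda$. So, for a large constant $K$, the following event has probability bounded below uniformly in $\lambda$: the box contains two points $i\ne j$, $\Psi(1)\le K$, and $\Psi(\lambda)\le K\lambda^{\alpha/a}$. On this event
$$w_j(1)\ge\frac{\lambda^{\alpha/a-1}}{2K},\qquad b_j(\lambda)\ge\frac13,\qquad1-w_j(\lambda)\ge w_i(\lambda)\ge\frac1{2K}.$$
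Therefore
$$1-L(\lambda)=\mathbb E\sum_jw_j(1)b_j(\lambda)(1-w_j(\lambda))\ge c\lambda^{\alpha/a-1}.$$
Letting $\lambda\to\infty$ in (6.4) forces $\alpha'\ge\alpha/a>\alpha$. This is a contradiction.

(iv) Since $Y(t)$ takes countably many values, $\mathcal Q(t)>0$.

With positive probability, a jump labelled $1$ covers $t$ and a jump labelled $2$ covers $t+s$. So $\mathcal C(t,s)<1$ almost surely.

On the other hand, add to the Poisson process one point chosen uniformly in $[K,2K]^2$. The resulting law is absolutely continuous with respect to the original one. As $K\to\infty$, the process $Y$ enters the added trap before time $t$ and stays there beyond $t+s$, with probability tending to one. So the essential supremum of $\mathcal C(t,s)$ is $1$, and $\mathcal C(t,s)$ is not constant. $\square$
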